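\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\sP}{\mathsf{P}}

\begin{document}
\title[Sharp uniqueness for the GP hierarchy on $\mathbb{T}^3$]{The sharp uniqueness threshold for the Gross--Pitaevskii hierarchy on $\mathbb{T}^3$, and a quantitative derivation of the cubic NLS}
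\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that solutions of the cubic Gross--Pitaevskii hierarchy on $\T^3$ are unique in the trace class Sobolev space $L^\infty_t\fH^\alpha$ if and only if $\alpha>\frac34$. We assume no positivity, admissibility, de Finetti representation or spacetime bound. Sohinger proved uniqueness for $\alpha=1$ among limits of bosonic $N$-body states. For $\alpha\le\frac34$ we construct smooth, arbitrarily small, non-zero solutions with zero initial data. The uniqueness proof is quantitative. We use it to derive the defocusing cubic NLS on $\T^3$ from many-body dynamics for $H^1$ data and every scaling exponent $\beta>0$, with an algebraic rate up to the high-energy tail of the initial state.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Setup of the problem}
Let $\Lambda=\T^3=(\R/2\pi\mathbb Z)^3$ and $\lambda\in\R$. The \emph{Gross--Pitaevskii (GP) hierarchy} is the linear system
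\begin{equation}\label{GP}
i\partial_t\gamma^{(k)}+(\Delta_{\vec x_k}-\Delta_{\vec x_k'})\gamma^{(k)}=\lambda B_{k+1}\gamma^{(k+1)},\qquad
B_{k+1}\gamma:=\sum_{j=1}^k\Tr_{k+1}[\delta(x_j-x_{k+1}),\gamma],
\end{equation}
for operators $\gamma^{(k)}(t)$ on $L^2(\Lambda^k)$, $k\ge1$, which we identify with their kernels. It is solved by $|u\ra\la u|^{\otimes k}$ whenever $u$ solves the cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=\lambda|u|^2u,\qquad u|_{t=0}=\phi .
\end{equation}
Write $S_j=(1-\Delta_{x_j})^{1/2}$, let $S$ be the product of the $S_j$ over all particles, and put
\[
\|\gamma\|_\alpha:=\Tr|S^\alpha\gamma S^\alpha|.
\]
The space $\fH^\alpha$ consists of the sequences $(\gamma^{(k)})_k$ which commute with permutations of the particles and satisfy $\|\gamma^{(k)}\|_\alpha\le M^{2k}$ for some $M$. In $L^\infty_t\fH^\alpha$ we require the same $M$ for all $t$.

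Sohinger \cite{So} proved that a mild solution in $L^\infty_t\fH^1$ is determined by its initial data, provided that at each time it is a weak-$*$ limit of marginals of bosonic $N$-body states. We call this proviso the \emph{de Finetti hypothesis}, since it serves to write the solution as an average of factorized states. He also asked about lower regularities. Our main result removes the hypothesis and finds all the regularities at which uniqueness holds without it.

\begin{maintheorem}[The uniqueness threshold]\label{T1}
Let $\lambda\neq0$ and $T_0>0$.
\begin{itemize}
\item[i)] If $\alpha>\frac34$, a mild solution of \eqref{GP} in $L^\infty_{[0,T_0]}\fH^\alpha$ is determined by its initial data.
\item[ii)] Given any numbers $\epsilon_k>0$, there is a non-zero solution of \eqref{GP} with zero initial data such that $\sup_t\|\gamma^{(k)}(t)\|_{3/4}\le\epsilon_k$ for all $k$. Its kernels are smooth in all variables, Hermitian, and symmetric in $\vec x_k$ and $\vec x_k'$ separately. Thus uniqueness fails for every $\alpha\le\frac34$.
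\end{itemize}
\end{maintheorem}

We next turn to the many-body problem. Let $V\ge0$ be a bounded, even, compactly supported function on $\R^3$. For $\beta>0$ let $V_N(x)=N^{3\beta}V(N^\beta x)$, periodized, and
\[
H_N=-\sum_{j=1}^N\Delta_j+\frac1N\sum_{i<j}V_N(x_i-x_j).
\]
For a symmetric unit vector $\Psi_N\in L^2(\Lambda^N)$, let $\gamma^{(k)}_{N,t}$ be the $k$-particle marginal of $e^{-itH_N}\Psi_N$. With $a_0$ the scattering length of $V$, set
\[
\lambda=\textstyle\int V\quad(\beta<1),\qquad\lambda=8\pi a_0\quad(\beta=1),\qquad\lambda=0\quad(\beta>1).
\]

\begin{maintheorem}[A quantitative derivation of the NLS on $\T^3$]\label{T2}
Let $\beta>0$, $E\ge1$, $T_0>0$ and $\phi\in H^1(\Lambda)$ with $\|\phi\|_{L^2}=1$, and let $u$ solve \eqref{NLS}. There are $c,C>0$, depending only on $V,\beta,E,T_0,\|\phi\|_{H^1}$, such that for all $\Psi_N$, $k\le N$ and $t\in[0,T_0]$,
\[
\Tr\big|\gamma^{(k)}_{N,t}-|u(t)\ra\la u(t)|^{\otimes k}\big|\le C2^k\Big(\frac1N+\Tr\big|\gamma^{(1)}_{N,0}-|\phi\ra\la\phi|\big|\Big)^c+4\|\mathbf 1(H_N>EN)\Psi_N\|.
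\]
In particular, if $\la\Psi_N,H_N\Psi_N\ra=O(N)$ and $\gamma^{(1)}_{N,0}\to|\phi\ra\la\phi|$ in trace norm, the left side tends to zero, uniformly on $[0,T_0]$.
\end{maintheorem}

The last assertion follows from Markov's inequality, by letting $N\to\infty$ and then $E\to\infty$. In \cite{So} it is obtained for $\beta<\frac35$, along a subsequence and without a rate. Our exponent $c$ is small, and we make no claim that it is optimal.

\subsection{Additional related results}
On $\R^3$, Erd\H os, Schlein and Yau \cite{ESY1} proved uniqueness at $\alpha=1$ using Feynman graphs. Klainerman and Machedon \cite{KM} proved it under an additional spacetime bound, and their approach was carried over to $\T^3$, for $\alpha>1$, in \cite{GSS}. The de Finetti method is due to T.~Chen, Hainzl, Pavlovi\'c and Seiringer \cite{CHPS}.

Under the de Finetti hypothesis, Ammari, Liard and Rouffort \cite{ALR} reduce uniqueness for \eqref{GP} to uniqueness of weak solutions of \eqref{NLS}. After the work of Herr and Sohinger \cite{HS} and Kishimoto \cite{Ki}, Luo and Zheng \cite{LZ} recently proved uniqueness for \eqref{NLS} in $C_tH^{1/2}(\T^3)$. Together, \cite{ALR} and \cite{LZ} cover $\alpha>\frac12$ under the de Finetti hypothesis, and we do not enlarge that range for such solutions. Theorem \ref{T1} shows that the hypothesis can be dropped exactly when $\alpha>\frac34$. We know of no earlier proof of this on $\T^3$, even for $\alpha=1$. The solutions in part ii) are not non-negative, and we leave open whether positivity alone lowers the threshold.

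The derivation in \cite{So} builds on \cite{EESY}. On $\R^3$, the case $\beta=1$ was treated without a rate in \cite{ESY2,ESY3}, and with rates for smoother data in \cite{Pi,BOS,BS}. X.~Chen and Holmer \cite{CH} obtained nearly optimal rates in a stronger norm for $H^1(\R^3)$ data, for short times and small $\beta$.

\subsection{Main ideas of the proof}
The dual of the trace norm is the operator norm. We therefore expand \emph{observables} backwards in time, as in \cite{FKS}, and estimate the resulting trees in operator norm. Operator norms of multilinear kernels are also central in \cite{DNY}. Each tree is a Picard iterate of an NLS with operator values, so that everything follows from one trilinear estimate.

The scalar proof of this estimate does not apply, because taking adjoints does not preserve the norms. The difficulty is the term $\bar u_{\rm high}u_{\rm low}u_{\rm low}$, which creates an entangled pair. This term has high modulation, and we place it in a space of multipliers of Bourgain's space $X^{0,b}$ \cite{B}. A splitting by modulation, and a comparison with a truncated flow in negative regularity, are used for the scalar equation in \cite{LZ}.

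Non-uniqueness combines an explicit right inverse of $B_{k+1}$ with the fact that the sets $\{x_i=x_j\}$ have zero capacity at $\alpha=\frac34$. For Theorem \ref{T2} we insert the many-body marginals into the dual expansion. The energy cutoff and the use of powers of $H_N$ follow \cite{EESY,ESY1}. The correction of observables by the scattering solution is in the spirit of \cite{Pi}.

\subsection{Organization of the paper}
Section \ref{S2} fixes notation, and Section \ref{S3} contains the trilinear estimate. The two parts of Theorem \ref{T1} are proved in Sections \ref{S4} and \ref{S5}. Theorem \ref{T2} is proved in Section \ref{S6}.

\section{Notation and facts from Harmonic and Functional Analysis}\label{S2}
Fix $0<\eps\le10^{-3}$ and set
\[
s=\tfrac34+4\eps,\qquad s'=\tfrac34+2\eps,\qquad p=\tfrac12+\eps,\qquad\vartheta=\tfrac\eps2,\qquad b=\tfrac1{2-\vartheta}>\tfrac12 .
\]
Implicit constants may depend on $\eps$ and $\lambda$. Until Section \ref{S6}, the letters $N,N_j$ denote dyadic integers.

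\subsection{Function spaces}
Let $\Pi_K$ be a Fourier multiplier with symbol $\psi(n/K)$, where $\psi$ is smooth and radial, $0\le\psi\le1$, $\psi=1$ for $|\xi|\le1$ and $\psi=0$ for $|\xi|\ge2$. Let $P_1=\Pi_1$ and $P_N=\Pi_N-\Pi_{N/2}$. These are convolutions with kernels bounded in $L^1$. For $v$ on $\R\times\Lambda$ with values in a Hilbert space, let
\[
\|v\|_{X^a}^2=\sum_n\int\la\tau+|n|^2\ra^{2a}\|\widehat v(\tau,n)\|^2\,d\tau .
\]
We call $|\tau+|n|^2|$ the modulation. Recall that $X^b\subset L^\infty_tL^2_x$.

We use functions whose values are linear maps $\mathcal H\to\mathcal K$ between finite-dimensional Hilbert spaces. No constant will depend on the dimensions. For such functions $g(x)$ and $u(t,x)$, with $\xi$ ranging over unit vectors, define
\begin{gather*}
|g|=\sup_\xi\|g\xi\|_{L^2_x},\qquad\|u\|_\infty=\sup_t|u(t)|,\qquad\|u\|_{X^a}=\sup_\xi\|u\xi\|_{X^a},\\
\|u\|_{\cM}=\sup\{\|uz\|_{X^0}:\ z\text{ is $\mathcal H$-valued},\ \|z\|_{X^b}\le1\}.
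\end{gather*}
These norms are translation invariant. They do not change when $u$ is replaced by $u\otimes1$, as one sees by expanding in a basis of the second factor. We suppress such identity factors. In particular $g\otimes h$ is a composition of $g$ and $h$, in either order. Note that $|g^*|\neq|g|$ in general.

We need one arithmetic fact \cite[Lemma 2.1]{Ki}: a sphere with center in $\mathbb Z^3$ contains $O(L^{1+2\eps})$ lattice points in any ball of radius $L\ge1$.

\begin{lemma}\label{Lprod}
If $g$ has spatial frequencies $O(L)$, then $\sup_x\|g(x)\|\lesssim L^{3/2}|g|$. If one of $g,h$ has spatial frequencies $O(L)$, then
\[
|gh|\lesssim L^{3/2}|g||h|,\qquad\|gh\|_{X^0}\lesssim L^{3/2}\|g\|_{X^0}\|h\|_{X^b},\qquad\|gh\|_{X^0}\lesssim L^p\|g\|_{X^b}\|h\|_{X^b}.
\]
\end{lemma}
\begin{proof}
The first claim is Bernstein's inequality for $g\xi$. For the others we may take $h$ vector-valued. Let $a\in\{0,b\}$ and $w(\sigma,n)=\la\sigma+|n|^2\ra^{2a}\la\tau-\sigma+|m-n|^2\ra^{2b}$. By Cauchy--Schwarz,
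\[
\|\widehat{gh}(\tau,m)\|^2\lesssim\Big(\sum_n\int\frac{d\sigma}{w}\Big)\sum_n\int w\,\|\widehat g(\sigma,n)\widehat h(\tau-\sigma,m-n)\|^2d\sigma,
\]
where $n$ runs over a ball of radius $O(L)$. The first factor is $O(L^3)$ for $a=0$. For $a=b$ it is $\lesssim\sum_n\la\tau+|n|^2+|m-n|^2\ra^{-2b}\lesssim L^{2p}$, because $2|n|^2+2|m-n|^2=|2n-m|^2+|m|^2$. Now integrate in $(\tau,m)$, and apply the definition of $\|g\|_{X^a}$ to each fixed vector $\widehat h(\sigma',n')$. The fixed-time bound is the same argument without $\tau$.
\end{proof}

\subsection{Density matrices}
Let $\sP_R$ be the orthogonal projection onto the Fourier modes with $|n_j|\le R$ for all $j$. An operator $J$ \emph{has frequencies $\le R$} if $J=\sP_RJ\sP_R$. We write $\Sym J$ for the average of the conjugates of $J$ by permutations, and $\delta_{ij}=\delta(x_i-x_j)$.

\begin{lemma}\label{Lform}
Let $a>\frac34$. Let $D$ be a two-particle Fourier matrix with bounded entries, supported on $n_1+n_2=n_1'+n_2'$. Then $\|S^{-a}DS^{-a}\|\lesssim_a1$. If the entries vanish when all four frequencies are at most $K$, then $\|S^{-a}DS^{-a}\|\lesssim_aK^{3/4-a}$.
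\end{lemma}
\begin{proof}
At total momentum $m$ the weighted matrix is dominated by $v(n_1)v(n_1')$, where $v(n)=\la n\ra^{-a}\la m-n\ra^{-a}$. By Cauchy--Schwarz, $\|v\|_{\ell^2}\lesssim1$, and the part of $v$ with $\max(|n|,|m-n|)>K$ has norm $O(K^{3/4-a})$.
\end{proof}

For a $k$-particle operator $J$, put
\[
\cA_0J=i[J,\Delta_{\vec x_k}],\qquad\cA J=-i\lambda\sum_{j=1}^k[J\otimes1,\delta_{j,k+1}].
\]
Define $\cA_K$ like $\cA$, with $\delta$ replaced by $\delta^K=\Pi_K^{\otimes2}\delta\,\Pi_K^{\otimes2}$.

\begin{definition}
Let $\alpha>\frac34$. A \emph{mild solution} is a weakly measurable element of $L^\infty_t\fH^\alpha$ such that, for all $J$ with bounded frequencies, $\Tr J\gamma^{(k)}$ is absolutely continuous and
\[
\partial_t\Tr J\gamma^{(k)}=\Tr(\cA_0J)\gamma^{(k)}+\Tr(\cA J)\gamma^{(k+1)}.
\]
\end{definition}
The last term is defined by Lemma \ref{Lform}. This is Duhamel's formula tested against Fourier modes, so it includes the mild solutions of \cite{So}.

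\section{Multilinear estimates}\label{S3}
Let $0<T\le1$, and let $I$ be a compact interval of length at most $T$. Put $\kappa=T^{-1/6}$ and $\omega_N=N^2+\kappa$. We consider operator-valued functions on $I\times\Lambda$ which are $C^1$ in $t$ and trigonometric polynomials in $x$.

\begin{definition}
The norm $\|u\|_Z$ is the infimum of the $A$ for which every $P_Nu$ can be written on $I$ as $v_N+y_N$ in the following way. The functions $v_N,y_N$ are defined on $\R\times\Lambda$ and have frequencies in the support of $P_N$. The function $v_N$ has modulation at most $\omega_N/1000$. Finally,
\[
\|v_N\|_{X^b}+N^\eps\|y_N\|_{\cM}+N^{\frac{1-\eps}2}\|y_N\|_\infty+\omega_N^{-1}\|1_I\partial_tP_Nu\|_\infty\le AN^{-s}.
\]
\end{definition}
The operators $\Pi_K$ are uniformly bounded on $Z$. Write $u_N=1_IP_Nu$. If $\|u\|_Z,\|u'\|_Z\le1$ and $z$ has frequencies $O(N')$, then
\begin{align}
\|u_N\|_\infty&\lesssim N^{-s},\label{Z1}\\
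\|u_Nz\|_{X^0}&\lesssim\min(N,N')^pN^{-s}\|z\|_{X^b},\label{Z2}\\
\|u_N\otimes u'_{N'}\|_{X^0}&\lesssim\min(N,N')^p(NN')^{-s}.\label{Z3}
\end{align}
Here $N'=\infty$ is allowed in \eqref{Z2}. These bounds follow from Lemma \ref{Lprod} and the definition of $\cM$. For $y_N\otimes y'_{N'}$ we use the fixed-time bound of that lemma.

Let $Q_N$ be a smooth cutoff to modulations $\le\omega_N/1000$, equal to one for modulations $\le\omega_N/2000$. Fix $\chi\in C_0^\infty(\R)$ with $\chi=1$ on $[-1,1]$. For $t_0\in I$,
\begin{equation}\label{free}
\|e^{i(t-t_0)\Delta}g\|_Z\lesssim\sup_NN^s|P_Ng|.
\end{equation}
To see this, split $\chi(t-t_0)e^{i(t-t_0)\Delta}P_Ng$ using $Q_N$ and $1-Q_N$. The second part is $O(N^{-10}|P_Ng|)$ in $X^b$, and Lemma \ref{Lprod} bounds its $\cM$ norm.

Let $\mathcal IF(t)=\int_{t_*}^te^{i(t-t')\Delta}F(t')\,dt'$, where $t_*$ is either endpoint of $I$. If $F$ is supported in $I$, then on $I$ we have $\mathcal IF=\mathcal DF$. Here $\mathcal D$ is the multiplier $\widehat h(\tau+|n|^2)$, with $h=\chi1_{(0,\infty)}$ or $h=-\chi1_{(-\infty,0)}$.

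\begin{lemma}\label{Lduh}
The operator $\mathcal D$ is bounded from $X^{b-1}$ to $X^b$. On functions with frequencies $\le2N$, the operator $\mathcal D(1-Q_N)$ is a spacetime convolution with a kernel of $L^1$ norm $O(\omega_N^{-1})$.
\end{lemma}
\begin{proof}
We have $|\widehat h^{(j)}(\mu)|\lesssim_j\la\mu\ra^{-1-j}$, which gives the first claim. The second operator is convolution in time with $k(t)e^{it\Delta}\Pi_{2N}$, where $\widehat k$ is $\widehat h$ smoothly restricted to $|\mu|\gtrsim\omega_N$. The function $k$ is bounded since $h$ is, and integration by parts gives $|k(t)|\lesssim\la\omega_Nt\ra^{-10}$. The kernel of $e^{it\Delta}\Pi_{2N}$ has $L^1(\Lambda)$ norm $O(\la N^2t\ra^3)$, by rescaling and periodizing the kernel on $\R^3$.
\end{proof}

\begin{proposition}\label{Ptri}
There is $\theta=\theta(\eps)>0$ such that
\[
\|\mathcal I(u_1^*\otimes u_2\otimes u_3)\|_Z\lesssim T^\theta\|u_1\|_Z\|u_2\|_Z\|u_3\|_Z.
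\]
\end{proposition}
\begin{proof}
Normalize the three norms to one, and let $F_N=1_IP_N(u_1^*\otimes u_2\otimes u_3)$. This is a sum of terms
\[
f=P_N(u_{1,N_1}^*\otimes W),\qquad W=u_{2,N_2}\otimes u_{3,N_3},
\]
and by symmetry we assume $N_2\ge N_3$. For a vector-valued $z$ we have
\begin{equation}\label{dual}
\int_\Lambda\la z,f\xi\ra\,dx=\int_\Lambda\la u_{1,N_1}P_Nz,W\xi\ra\,dx.
\end{equation}
Put $m=\min(N,N_1)$. Then Lemma \ref{Lprod} and \eqref{Z1}--\eqref{Z3} give
\begin{align}
\|f\|_\infty&\lesssim(N_1N_2N_3)^{-s}m^{3/2}N_3^{3/2},\label{E1}\\
\|f\|_{X^0}&\lesssim(N_1N_2N_3)^{-s}m^{3/2}N_3^p,\label{E2}\\
\|f\|_{X^{-b}}&\lesssim(N_1N_2N_3)^{-s}m^pN_3^p.\label{E3}
\end{align}
Since $s>\frac34$, summing \eqref{E1} yields
\begin{equation}\label{F1}
\|F_N\|_\infty\lesssim N^{3/2-s}.
\end{equation}

\smallskip\noindent\textbf{Step 1: the multiplier norm.} We claim that
\begin{equation}\label{F2}
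\|F_N\|_{\cM}\lesssim N^{3+p-3s}=N^{2-s-7\eps}.
\end{equation}
Estimate the first and third factors in pointwise operator norm, and the second by \eqref{Z2}. This gives
\begin{equation}\label{M1}
\|f\|_{\cM}\lesssim(N_1N_3)^{3/2-s}N_2^{p-s}.
\end{equation}
On the other hand, Lemma \ref{Lprod} and \eqref{E2} give
\begin{equation}\label{M2}
\|f\|_{\cM}\lesssim N^{3/2}m^{3/2}(N_1N_2)^{-s}N_3^{p-s}.
\end{equation}
If $N_2\le16N$, then $N_1\lesssim N$, and we sum \eqref{M1}. If $N_2>16N$ and $N_3\ge N$, we sum \eqref{M2}. If $N_2>16N$ and $N_3<N$, then $N_1\sim N_2$, and we sum the geometric mean of the two bounds, which is
\[
N^{3/2}N_2^{\frac34+\frac p2-2s}N_3^{\frac34+\frac p2-s}.
\]
Each of the three sums is $O(N^{3+p-3s})$.

\smallskip\noindent\textbf{Step 2: low modulations.} We claim that
\begin{equation}\label{F3}
\|Q_NF_N\|_{X^{b-1}}\lesssim T^{\vartheta/2}N^{-s}.
\end{equation}
If $N\lesssim\kappa$, this follows from \eqref{F1}, since $\|F_N\|_{X^0}\lesssim T^{1/2}N^{3/2-s}\lesssim T^{1/4}N^{-s}$. So let $N\gg\kappa$. For $F$ supported in $I$, H\"older's inequality gives
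\begin{equation}\label{interp}
\|Q_NF\|_{X^{b-1}}\lesssim\|Q_NF\|_{X^{-b}}^{1-\vartheta}\big(T^{1/2}\|F\|_\infty\big)^\vartheta.
\end{equation}

\emph{Case 1: $N_2\ge N/16$.} By \eqref{E1} and \eqref{E3}, the term $f$ contributes at most $CT^{\vartheta/2}N_2^{-s}(N_1N_3)^{p-s+\vartheta}$. This is summable and gives \eqref{F3}.

In the remaining cases $N_1\sim N$. The sum of these terms is $O(N^{3/2-s})$ in $\|\cdot\|_\infty$, and $\frac32\vartheta<\eps(1-\vartheta)$. By \eqref{interp}, it is enough to bound the sum of the $\|Q_Nf\|_{X^{-b}}$ by $CN^{-s-\eps}$.

\emph{Case 2: $N^{2/3}\le N_2<N/16$.} By \eqref{E3} the sum is $O(N^{p-s-2s/3})$, and $p-\frac23s<-\eps$.

\emph{Case 3: $N_2<N^{2/3}$.} Here $N_1\le4N$. Let $\|z\|_{X^b}\le1$ and $z'=Q_NP_Nz$. In \eqref{dual}, replace $u_{1,N_1}$ by $v+y$ as in the definition of $Z$; this is allowed since $W$ is supported in $I$. The part $y$ contributes at most
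\[
\|y\|_{\cM}\|W\|_{X^0}\lesssim N^{-s-\eps}N_2^{-s}N_3^{p-s},
\]
which is summable. Both $v$ and $z'$ have small modulation, so $vz'$ has time frequencies $\tau\le-N^2/5$. Only these frequencies of $W\xi$ contribute. The function $W\xi$ is $C^1$ on $I$ and jumps at the endpoints. Hence its part with $|\tau|\ge N^2/5$ has $L^2$ norm
\[
\lesssim N^{-2}\|1_I\partial_tW\|_\infty+N^{-1}\|W\|_\infty\lesssim\big(N^{-2}\omega_{N_2}+N^{-1}\big)N_2^{-s}N_3^{3/2-s}.
\]
Now $\omega_{N_2}\le2N^{4/3}$ and $\|vz'\|_{X^0}\lesssim N^{p-s}$. The total contribution of $v$ is therefore $O(N^{p-s-2/3})$, which proves \eqref{F3}.

\smallskip\noindent\textbf{Step 3: conclusion.} Take $v_N=\mathcal DQ_NF_N$ and $y_N=\mathcal D(1-Q_N)F_N$. By Lemma \ref{Lduh} and \eqref{F3}, $\|v_N\|_{X^b}\lesssim T^{\vartheta/2}N^{-s}$. By Lemma \ref{Lduh}, \eqref{F1} and \eqref{F2},
\[
N^\eps\|y_N\|_{\cM}+N^{\frac{1-\eps}2}\|y_N\|_\infty+\omega_N^{-1}\|F_N\|_\infty\lesssim\omega_N^{-1}N^{2-\eps/2-s}\le\kappa^{-\eps/4}N^{-s}.
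\]
The time derivative is bounded using $\partial_t\mathcal IF_N=i\Delta\mathcal IF_N+F_N$.
\end{proof}

\section{An unconditional uniqueness result}\label{S4}
\subsection{The dual expansion}
Fix a time $t_1$ and a $k$-particle operator $J$ with frequencies $\le R$, where $1\le R\le K$. Define operators $J_r(t)$ on $k+r$ particles by $J_{-1}=0$ and
\begin{equation}\label{Jr}
-\partial_tJ_r=\cA_0J_r+\Sym\cA_KJ_{r-1},\qquad J_0(t_1)=\Sym J,\qquad J_r(t_1)=0\quad(r\ge1).
\end{equation}
They all have frequencies $\le2K$.

\begin{proposition}\label{Pdual}
There is $C_0=C_0(\eps,\lambda)$ such that, for $t_1-T\le t\le t_1$ and $j\le k+r$,
\begin{align}
\|S^{-s}J_rS^{-s}\|&\le C_0^k(C_0T^\theta)^r\|J\|,\label{J1}\\
\|S_j^{s+s'}S^{-s}J_rS^{-s}\|+\|S^{-s}J_rS^{-s}S_j^{s+s'}\|&\le RC_0^k(C_0T^\theta)^r\|J\|.\label{J2}
\end{align}
\end{proposition}
\begin{proof}
\textbf{Trees.} Let $I=[t,t_1]$, $\Pi=\Pi_K$ and $\mathcal E=\sP_{2K}L^2(\Lambda)$. To each ordered ternary tree $\fa$ with $r$ internal vertices we attach a function $u_\fa(\tau,x):\mathcal E^{\otimes(r+1)}\to\mathcal E^{\otimes r}$, $\tau\in I$. For a single leaf, $u_\bullet(\tau,x)g=(e^{i(\tau-t)\Delta}g)(x)$. If the root has subtrees $\fa_1,\fa_2,\fa_3$, then
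\[
u_\fa(\tau)=-i\lambda\int_t^\tau e^{i(\tau-\tau')\Delta}\Pi\big[(\Pi u_{\fa_1})^*\otimes\Pi u_{\fa_2}\otimes\Pi u_{\fa_3}\big](\tau')\,d\tau'.
\]
For a forest $\fF=(\fa_1,\dots,\fa_k;\fb_1,\dots,\fb_k)$ with $r$ internal vertices in total, let
\[
J_\fF=\int J(\vec x_k;\vec x_k')\bigotimes_ju_{\fa_j}(t_1,x_j)^*\otimes\bigotimes_ju_{\fb_j}(t_1,x_j')\,d\vec x_k\,d\vec x_k'.
\]
Each leaf gives one tensor factor in the domain of $J_\fF$ (an input) or in its range (an output). Define the \emph{end} of a node as the leaf reached by always passing to the second child. Pair the ends of $\fa_j$ and $\fb_j$, and for each internal vertex pair the ends of its first and third children. Each pair consists of an input and an output, and we regard it as one particle. We claim that
\begin{equation}\label{forest}
J_r=\Sym\sum_\fF J_\fF .
\end{equation}
The values at $t=t_1$ agree, so apply $-\partial_t$ to the right side. The derivatives of the leaves give $\cA_0$. Since $u_\fa(t)=0$ for $\fa\ne\bullet$, the lower limit of an integral contributes only at a vertex whose three children are leaves. A forest with such a marked vertex is the same as a forest $\fF'$ with $r-1$ vertices and a marked leaf. If that leaf is the input of particle $j$, the contribution is $-i\lambda(J_{\fF'}\otimes1)\delta^K_{j,k+r}$. If it is the output, the contribution is $i\lambda\delta^K_{j,k+r}(J_{\fF'}\otimes1)$. Summing over the leaves gives $\cA_KJ_{\fF'}$, which proves \eqref{forest}.

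A forest has $2k+3r$ nodes, and it is determined by recording in depth-first order which of them are leaves. So there are at most $2^{2k+3r}$ forests, and it suffices to estimate each $J_\fF$.

\smallskip\noindent\textbf{Proof of \eqref{J1}.} The weights amount to replacing each leaf by $u_\bullet S^{-s}$, whose $Z$ norm is $O(1)$ by \eqref{free}. By Proposition \ref{Ptri}, a tree with $r$ vertices then satisfies $\|u_\fa\|_Z\le C(CT^\theta)^r$. By \eqref{Z1}, $|u_\fa(t_1)|$ obeys the same bound. Regard $u_\fa(t_1)$ as an operator into $L^2(\Lambda)\otimes\mathcal E^{\otimes r}$; its norm is $|u_\fa(t_1)|$. Then $J_\fF$ is the composition of $\bigotimes u_{\fb_j}(t_1)$, $J$, and the adjoint of $\bigotimes u_{\fa_j}(t_1)$. This gives \eqref{J1}.

\smallskip\noindent\textbf{Proof of \eqref{J2}.} Now one leaf is replaced by $u^\sharp=u_\bullet S^{s'}$ instead. Let $\fa$ be the tree containing it, with $r$ vertices. Since $\|JS_j^s\|+\|S_j^sJ\|\lesssim R\|J\|$, it suffices to prove
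\[
|S^{-s}u_\fa(t_1)|\le C(CT^\theta)^r.
\]
Let $\psi_0(\tau,x)g=(e^{i(\tau-t_1)\Delta}S^{-s}g)(x)$ for $g\in\mathcal E$, so that $\|\psi_0\|_Z\lesssim1$. The left side is the operator norm of $\int_\Lambda\psi_0(t_1)^*\otimes u_\fa(t_1)\,dx$. We move along the path from the root to the special leaf. Up to a constant, the last integral equals
\[
\int_I\int_\Lambda(\Pi\psi_0)^*\otimes(\Pi u_{\fa_1})^*\otimes\Pi u_{\fa_2}\otimes\Pi u_{\fa_3}.
\]
Suppose that the special leaf is in $\fa_i$. Up to reordering factors and taking an adjoint, this is $\int_I\int_\Lambda F^*\otimes u_{\fa_i}$, where $F=\Pi(g_1^*\otimes g_2\otimes g_3)$ and $g_1,g_2,g_3$ are, in some order, $\Pi\psi_0$ and the other two $\Pi u_{\fa_l}$. Put $\psi_1(\tau)=\int_\tau^{t_1}e^{i(\tau-\tau')\Delta}F(\tau')\,d\tau'$. If $\fa_i$ is not a leaf, Fubini's theorem gives an integral of the displayed form, with $\psi_1$ and $\fa_i$ in place of $\psi_0$ and $\fa$.

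We continue until we reach the special leaf. The result is $\int_\Lambda\psi(t)^*\otimes u^\sharp(t)\,dx$. Here $\|\psi\|_Z\le C(CT^\theta)^r$, by Proposition \ref{Ptri} applied once for each vertex. Since $|P_Nu^\sharp(t)|\lesssim N^{s'}$, the norm of this integral is $\lesssim\sum_NN^{s'-s}\|\psi\|_Z\lesssim\|\psi\|_Z$.
\end{proof}

\subsection{Proof of Theorem \ref{T1} i)}
Choose $\eps$ so that $s\le\alpha$. Let $(\gamma^{(k)})_k$ be a mild solution with $\|\gamma^{(k)}(t)\|_s\le M^{2k}$. Choose $T\le1$ with $C_0T^\theta M^2\le\frac14$, and let $t_1-T\le t_0\le t_1$. By \eqref{Jr} and the permutation symmetry of $\gamma^{(k)}$,
\begin{multline}\label{ident}
\Tr J\gamma^{(k)}(t_1)-\sum_{r=0}^n\Tr J_r(t_0)\gamma^{(k+r)}(t_0)\\
=\int_{t_0}^{t_1}\Big(\sum_{r=0}^n\Tr\big((\cA-\cA_K)J_r\big)\gamma^{(k+r+1)}+\Tr(\cA_KJ_n)\gamma^{(k+n+1)}\Big)dt .
\end{multline}
Combine \eqref{J2} with Lemma \ref{Lform} for $a=s'$, applied to $\delta-\delta^K$ on the particles $j$ and $k+r+1$. We obtain
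\[
\big\|S^{-s}\big((\cA-\cA_K)J_r\big)S^{-s}\big\|\lesssim K^{-2\eps}(k+r)RC_0^k(C_0T^\theta)^r\|J\|.
\]
The same bound without $K^{-2\eps}$ holds for $\cA_KJ_r$. Hence, with $C$ depending on $M$,
\begin{equation}\label{stab}
\Big|\Tr J\gamma^{(k)}(t_1)-\sum_{r=0}^n\Tr J_r(t_0)\gamma^{(k+r)}(t_0)\Big|\le C^kR\,(K^{-2\eps}+2^{-n})\|J\|.
\end{equation}
Apply this to the difference of two solutions which agree at $t_0$, and let $n,K\to\infty$. Then $\Tr J\gamma^{(k)}(t_1)=0$ for every $J$ with bounded frequencies, so $\gamma^{(k)}(t_1)=0$. Finitely many steps of length $T$ cover $[0,T_0]$.\qed

\section{A non-uniqueness result}\label{S5}
Call a kernel \emph{bosonic} if it is symmetric in the unprimed and in the primed variables separately. To a point $(\vec x;\vec x')$ attach the signed measure $\nu=\sum_j\delta_{x_j}-\sum_j\delta_{x_j'}$. For smooth kernels,
\[
(B_{k+1}\gamma)(\vec x;\vec x')=\int\gamma(\vec x,y;\vec x',y)\,d\nu(y).
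\]
Let $\sigma(y)$ be the cosine of the first coordinate of $y$, and let $\Phi=\int\sigma\,d\nu$. Let $\mathcal C_k$ be the space of smooth bosonic kernels on $[0,T_0]\times\Lambda^{2k}$ which vanish near $t=0$ and vanish where $|\Phi|\le c$, for some $c>0$. This space is preserved by differentiation and by taking adjoints.

\subsection{A right inverse of the collision operator}
\begin{lemma}\label{Linv}
For every $G\in\mathcal C_k$ there is $\gamma\in\mathcal C_{k+1}$ with $B_{k+1}\gamma=G$.
\end{lemma}
\begin{proof}
First treat $\nu$ as a fixed parameter with $\Phi\ne0$. On bosonic kernels with any numbers of unprimed and primed variables, define
\begin{gather*}
aG=\sum_i\sigma(x_i)G(\vec x\setminus x_i;\vec x'),\qquad a'G=\sum_iG(\vec x;\vec x'\setminus x_i'),\qquad DG=\int G(\vec x,y;\vec x',y)\,d\nu(y),\\
D_1G=\int G(\vec x,y;\vec x')\,d\nu(y),\qquad D_2G=\int\sigma(y)G(\vec x;\vec x',y)\,d\nu(y).
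\end{gather*}
An integral is zero if the required variable is missing. We have $[D,a]=D_2$, $[D,a']=D_1$, $[D_2,a']=\Phi$ and $[a,a']=[D_2,a]=[D_1,a']=0$. Therefore
\[
Da^ia'^jG=ij\,\Phi\,a^{i-1}a'^{j-1}G+i\,a^{i-1}a'^jD_2G+j\,a^ia'^{j-1}D_1G+a^ia'^jDG.
\]
The kernels $D_2G$, $D_1G$ and $DG$ have fewer variables than $G$. By induction on the number of variables, every $a^ia'^jG$ with $i,j\ge0$ lies in the range of $D$. In particular we obtain $R_\nu$ with $DR_\nu G=G$. It is a finite sum of products of $\Phi^{-1},a,a',D,D_1,D_2$, with coefficients independent of $\nu$.

Suppose that $G=0$ where $|\Phi|\le c$. Let $\zeta$ be smooth, zero on $[-\frac c2,\frac c2]$ and one outside $(-c,c)$. At a point of $\Lambda^{2k+2}$, define $\gamma$ to be the value of $\zeta(\Phi)R_\nu G$, where $\nu$ is now the measure attached to that point. Integration against $\nu$ is a sum of evaluations at the $x_j$ and $x_j'$, so $\gamma\in\mathcal C_{k+1}$. The points $(\vec x,y;\vec x',y)$ and $(\vec x;\vec x')$ have the same measure $\nu$. Hence $B_{k+1}\gamma=\zeta(\Phi)DR_\nu G=G$.
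\end{proof}

\subsection{Proof of Theorem \ref{T1} ii)}
\begin{lemma}\label{Lcap}
For each $m\ge2$ there are real symmetric trigonometric polynomials $\chi_l$ on $\Lambda^m$, vanishing whenever two variables coincide, such that $\|S^{3/4}(1-\chi_l)\|_{L^2}\to0$.
\end{lemma}
\begin{proof}
Let $z_L=\sum_{|n|\le L}\la n\ra^{-3}$, which tends to infinity, and let $\rho_L(x)=z_L^{-1}\sum_{|n|\le L}\la n\ra^{-3}e^{in\cdot x}$. Then $\rho_L(0)=1$ and $\|S^{3/4}\rho_L(x_i-x_j)\|_{L^2}^2=C/z_L\to0$. Multiplication by a fixed trigonometric polynomial is bounded in this norm. Choosing the $L_{ij}$ large one after another, we can therefore make $\prod_{i<j}(1-\rho_{L_{ij}}(x_i-x_j))$ as close to $1$ as we wish. Then we average over permutations.
\end{proof}

Choose a non-zero Hermitian $\gamma^{(1)}\in\mathcal C_1$ with $\sup_t\|\gamma^{(1)}\|_{3/4}\le\epsilon_1$. Suppose that a Hermitian $\gamma^{(k)}\in\mathcal C_k$ has been constructed. Then
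\[
G=\lambda^{-1}(i\partial_t+\Delta_{\vec x_k}-\Delta_{\vec x_k'})\gamma^{(k)}
\]
belongs to $\mathcal C_k$ and is anti-Hermitian. Lemma \ref{Linv} gives $\gamma\in\mathcal C_{k+1}$ with $B_{k+1}\gamma=G$. Since $(B_{k+1}\gamma)^*=-B_{k+1}\gamma^*$, we may replace $\gamma$ by its Hermitian part. With $m=k+1$ in Lemma \ref{Lcap}, put
\[
\gamma_l(t,\vec x;\vec x')=\big(1-\chi_l(\vec x)\chi_l(\vec x')\big)\,\gamma(t,\vec x;\vec x').
\]
This is a Hermitian element of $\mathcal C_{k+1}$. The collision operator only evaluates kernels where two unprimed or two primed variables coincide, so $B_{k+1}\gamma_l=G$.

Finally, expand $\gamma$ in the rank-one operators $|e_{\vec n}\ra\la e_{\vec n'}|$ of the Fourier basis. The coefficients decay rapidly, uniformly in $t$. Moreover,
\[
\|S^{3/4}(1-\chi_l)e_{\vec n}\|_{L^2}\lesssim_k\la\vec n\ra^{k+1}\|S^{3/4}(1-\chi_l)\|_{L^2}.
\]
Writing $1-\chi_l(\vec x)\chi_l(\vec x')=(1-\chi_l(\vec x))+\chi_l(\vec x)(1-\chi_l(\vec x'))$, we conclude that $\sup_t\|\gamma_l\|_{3/4}\to0$. Take $\gamma^{(k+1)}=\gamma_l$ with $l$ large. This completes the induction.\qed

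\section{The derivation of the defocusing cubic NLS on $\T^3$}\label{S6}
From now on $N$ is the number of particles, which we may assume to be large, and $\eps=10^{-3}$. Constants may depend on $V,\beta,E,T_0$ and $\|\phi\|_{H^1}$. Write $V_{ij}=V_N(x_i-x_j)$, and note that $\|V_N\|_{L^1}=\|V\|_{L^1}$. If $\Xi$ has frequencies $O(L)$ in $x_i$, Bernstein's inequality in that variable gives
\begin{equation}\label{bern}
\|U(x_i-x_j)\Xi\|\lesssim L^{3/2}\|U\|_{L^2}\|\Xi\|.
\end{equation}
Let $\mathcal S_N$ be the space of symmetric functions in the range of $\mathbf 1(H_N\le2EN)$. It is invariant under the dynamics.

\subsection{Approximation of the initial data}
Let $q=1-|\phi\ra\la\phi|$ and $\tau_N=\|\mathbf 1(H_N>EN)\Psi_N\|$.

\begin{lemma}\label{Lcut}
If $\tau_N\le\frac12$, there is a unit vector $\Psi\in\mathcal S_N$ such that
\[
\Tr\big||\Psi\ra\la\Psi|-|\Psi_N\ra\la\Psi_N|\big|\le2\tau_N,\qquad\la\Psi,q_1\Psi\ra\lesssim\la\Psi_N,q_1\Psi_N\ra^{1/2}+N^{-1}.
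\]
\end{lemma}
\begin{proof}
Take $\zeta\in C_0^\infty(-1,2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[0,1]$. Let $\Psi$ be the normalization of $\zeta(H_N/EN)\Psi_N$. The distance from $\Psi_N$ to the line through $\Psi$ is at most $\tau_N$, which gives the first bound.

Let $\mathcal N=N^{-1}\sum_jq_j$ and $G=1+H_N/N$, acting on symmetric functions. Since $V_N*|\phi|^2$ is bounded in $L^{3/2}$, the inequalities of H\"older and Sobolev give
\[
\|S_1\Xi\|+\|V_{12}^{1/2}\Xi\|+\|S_1q_1\Xi\|+\|V_{12}^{1/2}q_1\Xi\|\lesssim\|G^{1/2}\Xi\|.
\]
As a form on symmetric functions, $[G,\mathcal N]=N^{-1}[-\Delta_1+\frac{N-1}NV_{12},q_1]$. Hence $\|[G^{-1},\mathcal N]\|\lesssim N^{-1}$. Now $\zeta(H_N/EN)=F(G^{-1})$ for some $F\in C_0^\infty(\R)$, so Fourier inversion gives $\|[\zeta(H_N/EN),\mathcal N]\|\lesssim N^{-1}$. Thus $\|\mathcal N\Psi\|\lesssim\|\mathcal N\Psi_N\|+N^{-1}$, and the second bound follows from $\mathcal N^2\le\mathcal N$.
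\end{proof}

\subsection{A priori bounds}
Let $\varpi=N^{1/10}$, $w_j=\min(S_j,\varpi)$ and $A_k=w_1\cdots w_k$.

\begin{lemma}\label{Lapr}
There is $M\ge1$ such that, for all unit vectors $\Psi\in\mathcal S_N$ and $0\le k\le N^{1/5}$,
\[
\|A_kS_{k+1}\Psi\|+\|A_kV_{k+1,k+2}^{1/2}\Psi\|\le M^{k+1}.
\]
\end{lemma}
\begin{proof}
Let $m_k$ be the norm of $A_k$ on $\mathcal S_N$. Since $H_N+N$ preserves $\mathcal S_N$,
\[
\operatorname{Re}\la A_k^2\Psi,(H_N+N)\Psi\ra\le3ENm_k^2.
\]
Expand $H_N+N=\sum_jS_j^2+N^{-1}\sum_{i<j}V_{ij}$. The terms $S_j^2$, and the $V_{ij}$ with $i,j>k$, are non-negative and commute with $A_k$. By symmetry they contribute at least $cN(\|A_kS_{k+1}\Psi\|^2+\|A_kV_{k+1,k+2}^{1/2}\Psi\|^2)$.

Each of the at most $kN$ other pairs contributes $N^{-1}\operatorname{Re}\la(d-B)\Xi,V_{ij}\Xi\ra$. Here $d-B$ is $w_i^2$ or $w_i^2w_j^2$, with $d=\varpi^2$ or $\varpi^4$ respectively, and $\Xi$ is $\Psi$ with the other weights applied, so $\|\Xi\|\le m_k$. The operator $B$ is a sum of at most two operators of norm $\le d$, whose ranges have frequencies $\le\varpi$ in $x_i$ or in $x_j$. By \eqref{bern}, $\|V_{ij}^{1/2}B\|\lesssim d\varpi^{3/2}$. Completing the square, we see that the pair contributes at least $-CN^{-1}\varpi^7m_k^2$. As $k\varpi^7\le N$, the left side of the lemma is $O(m_k)$. In particular $m_{k+1}\lesssim m_k$, and we conclude by induction.
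\end{proof}

Fix a unit vector $\Psi\in\mathcal S_N$. Write $\Psi_t=e^{-itH_N}\Psi$ and $\la X\ra=\la\Psi_t,X\Psi_t\ra$, and let $\rho^{(k)}(t)$ be the marginals of $\Psi_t$. By Lemma \ref{Lapr},
\begin{equation}\label{apr}
\|\sP_{\varpi/2}\,\rho^{(k)}\sP_{\varpi/2}\|_1\le M^{2k}\qquad(k\le N^{1/5}).
\end{equation}

\subsection{A comparison with the truncated hierarchy}
Let $f_N$ be the solution on $\R^3$ of $(-2\Delta+N^{-1}V_N)f_N=0$ with $f_N\to1$ at infinity. Then $0\le f_N\le1$. Put $\mu_N=V_Nf_N$, $\lambda_N=\int\mu_N$ and $g_0=N(1-f_N)=\mu_N*(8\pi|x|)^{-1}$. If $\beta<1$, then $g_0\lesssim N^\beta$, so $\lambda_N=\int V+O(N^{\beta-1})$. If $\beta=1$, then $\lambda_N=8\pi a_0$ by scaling. If $\beta>1$, then $\lambda_NN^\beta\lesssim g_0\le N$ on the support of $V_N$. In all cases $|\lambda_N-\lambda|+N^{-\beta}\lesssim N^{-c_0}$ for some $c_0\in(0,1]$.

For $L'\ge1$, define $g=(-2\Delta)^{-1}(1-\Pi_{L'})\mu_N$ on $\Lambda$. By Plancherel's theorem, $\|g\|_{L^2}\lesssim L'^{-1/2}$. The periodic Green function of $-2\Delta$ differs from $(8\pi|x|)^{-1}$ by a bounded function near $0$, and its image under $\Pi_{L'}$ is $O(L')$. Hence $|g-g_0|\lesssim L'$ on the support of $V_N$. Since $V_N=\mu_N+N^{-1}V_Ng_0$, we obtain
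\begin{equation}\label{scat}
V_N=(-2\Delta+N^{-1}V_N)g+\lambda\Pi_{L'}\delta+\varrho,\qquad|\varrho|\lesssim L'^4N^{-c_0}+L'N^{-1}V_N .
\end{equation}

\begin{lemma}\label{Lcons}
There are $A\ge1$ and $\eta>0$ such that $K=N^\eta$ and $L=K^A$ satisfy $L^5\ll\varpi$ and the following holds. Let $m\le3\log_2N$ and $0\le t_1-t_0\le1$. Let $J(t)$ be a $C^1$ family of $m$-particle operators with frequencies $\le2K$ and $\|S^{-1}JS^{-1}\|+\|S^{-1}\dot JS^{-1}\|\le1$. Then
\[
\Big|\big[\la J\ra\big]_{t_0}^{t_1}-\int_{t_0}^{t_1}\la\dot J+\cA_0J+\cA_LJ\ra\,dt\Big|\lesssim M^{2m}K^{-3}.
\]
\end{lemma}
\begin{proof}
Let $L'=L^5$. Write $X\prec Y$ for $|X|\le CM^{2m}K^CY$, with $C$ independent of $A$, $\eta$, $m$ and $N$. Powers of $m$ are absorbed, since $m\le K$ for large $N$.

Apart from $J$ or $\dot J$, each term below involves operators acting on at most four particles. For every other particle of $J$, we move a weight $w_j$ from each side of $J$ onto $\Psi_t$. What remains of $J$ has norm $O(K^8)$, and Lemma \ref{Lapr} bounds the weighted versions of $\Psi_t$, $S_i\Psi_t$ and $V_{ij}^{1/2}\Psi_t$. So in estimates written with $\prec$ we may treat $J$, $\dot J$ and these three vectors as bounded.

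By \eqref{bern}, $\la[J,V_{ij}]\ra\prec1$. The Schr\"odinger equation and symmetry therefore give
\[
\partial_t\la J\ra-\la\dot J+\cA_0J\ra+i\sum_{j=1}^m\la[J,V_{j,m+1}]\ra\prec N^{-1}.
\]
By taking adjoints and relabeling, it is enough to compare the time integrals of $\la JV_{10}\ra$ and $\lambda\la J\delta^L_{10}\ra$. Here $0$ is the new label of particle $m+1$. Let $\widetilde J=J\otimes\Pi_L$, with $\Pi_L$ acting on $x_0$. Then
\[
|\la(J-\widetilde J)V_{10}\ra|\le\|V_{10}^{1/2}J^*(1-\Pi_L)\Psi_t\|\,\|V_{10}^{1/2}\Psi_t\|\prec L^{-1}.
\]
Insert \eqref{scat} into $\la\widetilde JV_{10}\ra$. The remainder $\varrho$ contributes $\prec L'^4N^{-c_0}$. Next, $\widetilde J\,(\Pi_{L'}\delta)(x_1-x_0)-J\delta^L_{10}$ has frequencies $O(L')$. It equals $J$ times a two-particle matrix which vanishes when all four frequencies are at most $L$. By Lemma \ref{Lform} with $a=1$ and \eqref{apr}, its expectation is $\prec L^{-1/4}$.

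It remains to treat the first term of \eqref{scat}. Let $g$ stand for $g(x_1-x_0)$, and put
\[
X=\widetilde Jg,\qquad\Xi=\widetilde J^*\Psi_t,\qquad\mathsf h=-\Delta_0-\Delta_1+N^{-1}V_{10}.
\]
We have $\la X\mathsf h\ra=\la\mathsf h(g\Xi),\Psi_t\ra$ and
\[
\mathsf h(g\Xi)-\big((-2\Delta+N^{-1}V_N)g\big)\Xi=\sum_{i=0,1}\big(g\Delta_i\Xi-2\nabla_i\cdot(g\nabla_i\Xi)\big).
\]
Paired with $\Psi_t$, the right side is $\prec L^2\|g\|_{L^2}$ by \eqref{bern}. So we need only estimate the time integral of
\[
\la X\mathsf h\ra=i\partial_t\la X\ra-i\la\dot X\ra+\la\mathsf hX\ra+\la[H_N-\mathsf h,X]\ra .
\]
By \eqref{bern}, $\la X\ra$ and $\la\dot X\ra$ are $\prec\|g\|_{L^2}$. All Laplacians in the last two terms either cancel or fall on $\widetilde J$, and they contribute $\prec L^2\|g\|_{L^2}$.

At most $(m+1)N$ interactions $N^{-1}V_{ij}$ remain, and in each we may take $i\le m$. By \eqref{bern},
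\[
|\la V_{ij}X\ra|\le\|V_{ij}^{1/2}\Psi_t\|\,\|V_{ij}^{1/2}\widetilde Jg\Psi_t\|\prec L^{3/2}\|g\|_{L^2}.
\]
The terms $\la XV_{ij}\ra$ occur only for $\{i,j\}\ne\{0,1\}$, and they are bounded by $\|V_{ij}^{1/2}g\Xi\|\,\|V_{ij}^{1/2}\Psi_t\|$. If neither index is $0$ or $1$, apply \eqref{bern} twice. If $i\in\{0,1\}$, apply Bernstein's inequality to $\Xi$ in $(x_0,x_1)$ and use $\iint V_{ij}g^2\,dx_0\,dx_1=\|V\|_{L^1}\|g\|_{L^2}^2$. In both cases $\la XV_{ij}\ra\prec L^{3/2}\|g\|_{L^2}$.

Since $L^2\|g\|_{L^2}\lesssim L^{-1/2}$, the total error is $\prec L^{-1/4}+L^{20}N^{-c_0}$. Choose $A$ large, and then $\eta$ small.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
If $\tau_N>\frac12$, there is nothing to prove. Otherwise, by Lemma \ref{Lcut}, it suffices to estimate the marginals $\rho^{(k)}$ of the vector $\Psi$ given there. The solution $u$ is global and bounded in $H^1$ \cite{B}, and we enlarge $M$ so that $\|u(t)\|_{H^1}\le M$. Put
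\[
\sigma^{(k)}=\rho^{(k)}-|u\ra\la u|^{\otimes k},\qquad D(t)=\sup_{1\le k\le N}2^{-k}\Tr|\sigma^{(k)}(t)|.
\]
Choose $T$ and $t_0,t_1$ as in Section \ref{S4}, and $K,L$ as in Lemma \ref{Lcons}. Let $R=K^\eps$, $n=\lceil\log_2N\rceil$ and $k\le n$. Let $J$ have frequencies $\le R$ and $\|J\|\le1$.

The estimate \eqref{stab} holds for $|u\ra\la u|^{\otimes k}$. We claim that it also holds for $\rho^{(k)}$. By \eqref{Jr} and Proposition \ref{Pdual},
\[
\|S^{-1}J_rS^{-1}\|+\|S^{-1}\dot J_rS^{-1}\|\lesssim(k+r)K^2C_0^k(C_0T^\theta)^r.
\]
So Lemma \ref{Lcons} gives \eqref{ident} for $\rho^{(k)}$, with $\cA_L$ in place of $\cA$, up to an error $C^kK^{-1}$. All operators in this identity have frequencies $\le2L$. Its right side is therefore estimated exactly as before, using \eqref{apr}. This proves the claim.

For $m\le2n$, the three lines theorem and \eqref{apr} give
\[
\|\sP_{2K}\sigma^{(m)}\sP_{2K}\|_s\le\big(\Tr|\sigma^{(m)}|\big)^{1-s}\|\sP_{2K}\sigma^{(m)}\sP_{2K}\|_1^s\le2(2M^2)^mD^{1-s}.
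\]
Together with \eqref{J1} and \eqref{stab}, this yields $|\Tr J\sigma^{(k)}(t_1)|\le C^k(D(t_0)^{1-s}+K^{-\eps})$. The bound on the kinetic energy gives $\Tr|\sigma^{(k)}-\sP_R\sigma^{(k)}\sP_R|\le4M\sqrt k/R$. Taking the supremum over $J$, we find
\[
\Tr|\sigma^{(k)}(t_1)|\le C^k\big(D(t_0)^{1-s}+N^{-\eta\eps}\big)\qquad(k\le n).
\]
We also have $\Tr|\sigma^{(k)}|\le2$ for every $k$. For $k\le n$ we take a weighted geometric mean of the two bounds, and for $k>n$ we use the second. This gives
\[
D(t_1)\le C\big(D(t_0)+N^{-1}\big)^c
\]
for some $c>0$. After $\lceil T_0/T\rceil$ steps, $D(t)\le C(D(0)+N^{-1})^c$ on $[0,T_0]$, with new constants. Finally,
\[
\Tr|\sigma^{(k)}(0)|\le2\big(k\la\Psi,q_1\Psi\ra\big)^{1/2},\qquad\la\Psi_N,q_1\Psi_N\ra\le\Tr\big|\gamma^{(1)}_{N,0}-|\phi\ra\la\phi|\big|,
\]
and Lemma \ref{Lcut} completes the proof.\qed

\end{document}
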